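\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title[Two dyadic lattices]{Two dyadic lattices give a dimension-free John--Nirenberg inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On one dyadic lattice, the John--Nirenberg inequality loses a factor exponential in the dimension $n$. We show that the loss disappears when a second lattice, the translate by $(\frac13,\dots,\frac13)$, is added. If $h(t)\to\infty$ and the averages of $h(|\varphi-\av{\varphi}{J}|)$ over the cubes $J$ of these two lattices are bounded, then $\varphi$ is exponentially integrable on $\T^n$ and its monotone rearrangement is in BMO. The constants do not depend on $n$, and $n=\infty$ is allowed. We also obtain a dimension-free dyadic Fefferman--Stein inequality and a Burkholder--Rosenthal inequality with no term for the jumps. Finally, we determine which families of diagonal translates give such bounds. For all other families the loss has exact order $2^{n/2}$.
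\end{abstract}

\maketitle

\section{Introduction and main results}

Throughout, $\T=\R/\Z$ and $\one=(1,\dots,1)$. We write $|E|$ for the Lebesgue measure of a set in $\T^n$ or $\R^n$, and $\av{\varphi}{E}$ for the mean of a real function $\varphi$ on $E$. For $\alpha\in\T$ and $j\ge0$, let $D^\alpha_j$ be the partition of $\T^n$ into the cubes
$$
\alpha\one+2^{-j}\big(k+[0,1)^n\big),\qquad k\in\Z^n.
$$
The union $D^\alpha$ of these partitions is a \emph{dyadic lattice}. If $S\subset\T$ is at most countable and contains $0$, we put $D^S=\bigcup_{\alpha\in S}D^\alpha$ and
$$
\|\varphi\|_S=\sup_{J\in D^S}\av{|\varphi-\av{\varphi}{J}|^2}{J}^{1/2}.
$$
Thus $S=\{0\}$ gives the dyadic BMO norm. More generally, for a Borel function $h\colon[0,\infty)\to[0,\infty)$ with $h(t)\to\infty$ as $t\to\infty$, set
$$
K_{h,S}(\varphi)=\sup_{J\in D^S}\av{h(|\varphi-\av{\varphi}{J}|)}{J},
\qquad h^{-1}(y)=\sup\{t\ge0\colon h(t)\le y\}.
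$$
We denote by $\varphi^*$ the non-increasing function on $(0,1)$ with the same distribution as $\varphi$, and by $\|\varphi^*\|_{\BMO}$ its quadratic BMO norm over all subintervals of $(0,1)$.

It has been known since the work of John~\cite{john} and Str\"omberg~\cite{stromberg} that very weak control of oscillations forces the exponential integrability of John and Nirenberg~\cite{jn}; see also~\cite{ly}. Logunov, Slavin, Stolyarov, Vasyunin, and Zatitskiy~\cite{lsv} gave explicit estimates. For a class of concave $h$ they proved
$$
\|\varphi\|_{\{0\}}\le 2^{-n/2-1}\,h^{-1}\big(2^{n+2}K_{h,\{0\}}(\varphi)\big),
$$
and deduced the same bound for all cubes. The powers of $2^n$ come from splitting a cube into its children, and on one lattice exponential losses cannot be avoided. The dyadic John--Nirenberg constant decays exponentially~\cite{sv}, and by~\cite{svz}
\begin{equation}\label{one}
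\sup_\varphi\frac{\|\varphi^*\|_{\BMO}}{\|\varphi\|_{\{0\}}}=\frac{1+2^n}{2^{1+n/2}}.
\end{equation}

With all cubes available the situation is better. Wik~\cite{wik} reduced the loss to $\sqrt n$, and Cwikel, Sagher, and Shvartsman~\cite{css} showed that a dimension-free inequality would follow from a statement about three sets. Xie~\cite{xie} has recently proved that statement, using subdivisions by the primes $2,3,5,7$. Remark~7 of~\cite{xie} reports simplifications and refinements by S\o vik, Wu and Wang, Peng, Tang and Zheng, and Nie, which need only the primes $2$ and $3$. In Xie's scheme each parent cube is subdivided afresh by other primes, so the number of lattices in use at a given scale is unbounded. The usual passage from dyadic cubes to all cubes, Mei's theorem~\cite{mei}, takes $n+1$ lattices and costs an exponential factor.

Can a fixed number of dyadic lattices give dimension-free estimates? We show that two suffice, even under the weakest integral conditions. Let
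$$
d(S)=\inf_{j\ge0}\ \sup_{\alpha\in S}\ \dist(2^j\alpha,\Z).
$$
For two lattices this is the quantity used in~\cite{mei}. The main example is $S=\{0,\frac13\}$, for which $d(S)=\frac13$.

\begin{theorem}\label{t1}
Suppose that $d(S)>0$. There is a constant $C$, depending only on $d(S)$, with the following property. Let $n\ge1$, let $h$ be as above, and let $\varphi\in L^1(\T^n)$ satisfy $K_{h,S}(\varphi)<\infty$. Put $a=h^{-1}\big(CK_{h,S}(\varphi)\big)$. Then, for any median $m$ of $\varphi$,
\begin{equation}\label{tail}
\big|\{x\in\T^n\colon|\varphi(x)-m|>Ca\lambda\}\big|\le 2e^{-\lambda},\qquad\lambda\ge0,
\end{equation}
and
\begin{equation}\label{rearr}
\|\varphi^*\|_{\BMO}\le Ca.
\end{equation}
\end{theorem}

\begin{remark}
Taking $h(t)=t^2$ gives $\|\varphi^*\|_{\BMO}\le C\|\varphi\|_{\{0,1/3\}}$ with an absolute constant, in contrast to~\eqref{one}. So every one-dimensional integral estimate for BMO transfers to $\varphi$ at a price independent of $n$. The conclusions concern the distribution of $\varphi$ on the whole torus. We make no claim about its distribution on an individual cube, nor about the best value of $C$.
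\end{remark}

The oscillations need not be uniformly bounded. On $\T^n$ take the lattices $D^0$ and $D^{1/3}$. On $\R^n$ take the two lattices formed by the cubes
$$
2^{-j}\big(k+[0,1)^n\big)\quad\text{and}\quad 2^{-j}\big(k+\tfrac{(-1)^j}{3}\one+[0,1)^n\big),\qquad j\in\Z,\ k\in\Z^n.
$$
Given $s\in(0,1)$ and $a\ge0$, call a cube $J$ \emph{$a$-good} for $\varphi$ if
$$
|\{x\in J\colon|\varphi(x)-c|>a\}|\le s|J|\quad\text{for some }c\in\R.
$$
Let $M_s^\#\varphi(x)$ be the infimum of those $a$ for which every cube of the two lattices containing $x$ is $a$-good. This is the local sharp function of~\cite{stromberg,jt}, restricted to our cubes. It is at most $1/s$ times the corresponding sharp function of Fefferman and Stein~\cite{fs}.

\begin{theorem}\label{t2}
There are absolute constants $s$ and $C$ such that, for all $n\ge1$ and $1\le p<\infty$,
$$
\|\varphi-m\|_{L^p(\T^n)}\le Cp\,\|M_s^\#\varphi\|_{L^p(\T^n)},
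\qquad
\|\varphi\|_{L^p(\R^n)}\le Cp\,\|M_s^\#\varphi\|_{L^p(\R^n)}.
$$
In the first inequality $\varphi$ is any measurable function and $m$ is a median of $\varphi$. In the second we assume that $|\{|\varphi|>\lambda\}|<\infty$ for all $\lambda>0$.
\end{theorem}

The next result also makes sense on $\T^\infty$. Let $E_j$ and $E_j'$ be the conditional expectations given the first $j$ binary digits of all the numbers $x_i$ and of all the numbers $x_i-\frac13$, respectively. For finite $n$ they average over the cubes of $D_j^0$ and $D_j^{1/3}$. For $n=\infty$ we define $K_{h,\{0,1/3\}}(\varphi)$ as the supremum of the $L^\infty$ norms of $E_jh(|\varphi-E_j\varphi|)$ and $E'_jh(|\varphi-E'_j\varphi|)$. The conditional square function of the first filtration is
$$
\sigma(\varphi)=\Big(\sum_{j\ge0}E_j|E_{j+1}\varphi-E_j\varphi|^2\Big)^{1/2},
$$
and $\sigma'(\varphi)$ is that of the second.

\begin{theorem}\label{t3}
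For $S=\{0,\frac13\}$, Theorem~\ref{t1} remains true when $n=\infty$. Moreover, there is an absolute constant $C$ such that, for $1\le n\le\infty$, $2\le p<\infty$, and $\varphi\in L^2(\T^n)$,
\begin{equation}\label{ros}
\Big\|\varphi-\int\varphi\,\Big\|_p\le Cp\,\big(\|\sigma(\varphi)\|_p+\|\sigma'(\varphi)\|_p\big).
\end{equation}
\end{theorem}

\begin{remark}
For one filtration, the Burkholder--Rosenthal inequality~\cite{burk} has the additional term $\big\|\sup_j|E_{j+1}\varphi-E_j\varphi|\big\|_p$, and this term is needed. Indeed, if $n=\infty$ and $\varphi\in L^2$ depends only on the first digits of the $x_i$, then $\sigma(\varphi)$ is constant and the dyadic BMO norm is finite. Yet $\varphi$ can have any distribution with finite variance. Each filtration alone thus gives no integrability beyond $L^2$.
\end{remark}

Our last theorem shows that the condition on $S$ is exactly the right one, and that no intermediate growth occurs.

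\begin{theorem}\label{t4}
If $d(S)=0$, then for every $n\ge1$
$$
2^{n/2-2}\le\sup_\varphi\frac{\|\varphi^*\|_{\BMO}}{\|\varphi\|_S}\le2^{n/2}.
$$
In this case~\eqref{tail} with $h(t)=t^2$ also fails for every $C$ independent of $n$.
\end{theorem}

The main estimate is proved by heat flow. The lattices are used once, to split the Laplacian into two operators, each acting within the cubes of one lattice. This turns the hypothesis into a Schr\"odinger-type inequality for the heat extension of an indicator function. The coefficient of the gradient in that inequality is too large to be of use, but the inequality improves itself. The improvement rests on the subadditivity of Gaussian rotation sensitivity, which we borrow from Kindler and O'Donnell~\cite{ko}. Two simple Bellman functions then finish the proof. The reduction to three sets follows~\cite{css}. Bellman functions were combined with the heat semigroup for dimension-free BMO estimates in~\cite{sz}, under a pointwise hypothesis on heat averages that is not available here.

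Section~\ref{s2} derives Theorem~\ref{t1} from Lemma~\ref{key}, which is proved in Section~\ref{s3}. Theorems~\ref{t2} and~\ref{t3} are proved in Sections~\ref{s4} and~\ref{s5}. Section~\ref{s6} contains the example behind Theorem~\ref{t4}.

\section{Proof of Theorem~\ref{t1}}\label{s2}

In this section and the next, $n$ is finite and $d=d(S)>0$. All sets and functions are measurable, and $\theta_A(J)=|A\cap J|/|J|$. Everything follows from the next lemma.

\begin{lemma}\label{key}
There are constants $s\in(0,1)$ and $C_0$, depending only on $d$, with the following property. If $A\subset\T^n$, $\gamma\colon\T^n\to[0,1]$, and
\begin{equation}\label{hyp}
\theta_A(J)\big(1-\theta_A(J)\big)\le s+\av{\gamma}{J}\qquad\text{for all }J\in D^S,
\end{equation}
then $|A|(1-|A|)\le C_0\int\gamma$.
\end{lemma}

We fix this $s$ and put $C_1=2C_0$ and $\rho=C_1/(1+C_1)$.

\begin{lemma}\label{three}
Let $\T^n$ be the disjoint union of $A$, $B$, and $G$. If $\min\{\theta_A(J),\theta_B(J)\}\le s$ for all $J\in D^S$, then $\min\{|A|,|B|\}\le C_1|G|$.
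\end{lemma}
\begin{proof}
On each cube, $\theta_A(1-\theta_A)\le\min\{\theta_A,\theta_B+\theta_G\}\le s+\theta_G$. Apply Lemma~\ref{key} with $\gamma=\chi_G$, and note that $|A|(1-|A|)\ge\frac12\min\{|A|,|B|\}$.
\end{proof}

Let $\Omega_a$ be the union of the cubes in $D^S$ that are not $a$-good for $\varphi$.

\begin{lemma}\label{good}
Let $m$ be a median of $\varphi$, and let $N(\lambda)=|\{\varphi>m+\lambda\}|$. Then
\begin{equation}\label{gl}
N(\lambda+2a)\le\rho N(\lambda)+|\Omega_a|,\qquad \lambda\ge0,\ a\ge0.
\end{equation}
The same holds with $|\{\varphi<m-\lambda\}|$ in place of $N(\lambda)$.
\end{lemma}
\begin{proof}
Let
$$
A=\{\varphi>m+\lambda+2a\}\setminus\Omega_a,\qquad B=\{\varphi\le m+\lambda\}\setminus\Omega_a,
$$
and let $G$ be the rest of the torus. Suppose that $\theta_A(J)>s$ and $\theta_B(J)>s$. Then $J$ is not contained in $\Omega_a$, so it is $a$-good. Hence some set $\{|\varphi-c|\le a\}$ meets both $A$ and $B$, which is impossible. Thus Lemma~\ref{three} applies.

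Since $N\le\frac12$ on $[0,\infty)$, both $|A|$ and $|B|$ are at least $N(\lambda+2a)-|\Omega_a|$. Therefore
$$
N(\lambda+2a)-|\Omega_a|\le C_1\big(N(\lambda)-N(\lambda+2a)+|\Omega_a|\big),
$$
which is~\eqref{gl}. For the last statement replace $\varphi$ by $-\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t1}]
Take $C\ge1/s$. We have $h(t)>CK_{h,S}(\varphi)$ for $t>a$, so by Chebyshev's inequality every cube is $a$-good, with $c=\av{\varphi}{J}$. Thus $\Omega_a=\varnothing$, and iterating~\eqref{gl} gives
$$
|\{|\varphi-m|>2ak\}|\le\rho^k,\qquad k=0,1,2,\dots
$$
This implies~\eqref{tail} once $C$ is large in terms of $\rho$; note that~\eqref{tail} is trivial for $\lambda\le\log2$.

Now take $\varphi^*$ right-continuous and $m=\varphi^*(\frac12)$. If $t\le\frac12$, then~\eqref{gl} with $m+\lambda=\varphi^*(t)$ gives $\varphi^*(\rho t)\le\varphi^*(t)+2a$. Similarly, $\varphi^*(t')\ge\varphi^*(t)-2a$ if $t\ge\frac12$ and $1-t'>\rho(1-t)$. With $\xi(t)=\log\frac{1-t}{t}$, it follows that
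$$
|\varphi^*(t)-\varphi^*(t')|\le C'a\,\big(1+|\xi(t)-\xi(t')|\big),\qquad t,t'\in(0,1),
$$
where $C'$ depends only on $\rho$. Square this and average over $t,t'$ in an interval. Since $\xi\in\BMO(0,1)$, we obtain~\eqref{rearr}.
\end{proof}

\section{Proof of Lemma~\ref{key}}\label{s3}

Here $\|\cdot\|$ and $(\cdot,\cdot)$ are the norm and the inner product of $L^2(\T^n)$. Let $Z_t$ be a centered Gaussian vector with covariance $2tI$, and let $P_tg(x)=\mathbb E\,g(x+Z_t)$ be the heat semigroup. Put
\begin{equation}\label{H}
\cH_t(g)=(g-P_tg,g)=\frac12\int\mathbb E\,|g(x+Z_t)-g(x)|^2\,dx.
\end{equation}
By Parseval's identity, $\cH_t(g)\le t\|\nabla g\|^2$ for Lipschitz $g$. We first show that two lattices control this quadratic form.

\begin{lemma}\label{split}
For every $t>0$ there are $j\ge0$ and $\alpha\in S$ such that the following holds. Let $U_1$ and $U_2$ be the operators of averaging over the cubes of $D^0_j$ and $D_j^\alpha$, and let
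$$
\cV_t(g)=\|g-U_1g\|^2+\|g-U_2g\|^2.
$$
Then $\cV_t(g)\le t\|\nabla g\|^2$ for Lipschitz $g$, and $\cH_t(g)\le\Lambda\cV_t(g)$ for $g\in L^2$, where $\Lambda=80d^{-2}$.
\end{lemma}
\begin{proof}
We use Poincar\'e's inequality on a cube of side $\ell$, whose constant is $\ell^2/\pi^2$ in every dimension. If $t\ge1$, take $j=0$; then $\cV_t(g)$ is twice the variance of $g$, and both claims are clear. If $t<1$, choose $\ell=2^{-j}$ with $\ell^2\le t<4\ell^2$, and $\alpha\in S$ with $\dist(2^j\alpha,\Z)\ge d/2$. The first claim again follows from Poincar\'e's inequality.

For $y\in\T$ let $\delta_1(y)=\dist(y,\ell\Z)$ and $\delta_2(y)=\dist(y,\alpha+\ell\Z)$. Then $\delta_1+\delta_2\ge d\ell/2$. The functions $w_k=\delta_k/(\delta_1+\delta_2)$ satisfy
$$
0\le w_k\le1,\qquad w_1+w_2=1,\qquad |w_k'|\le\frac2{d\ell}.
$$
For a trigonometric polynomial $\psi$ define
$$
L_k\psi=\sum_{i=1}^n\partial_i\big(w_k(x_i)\,\partial_i\psi\big),\qquad k=1,2.
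$$
Clearly $L_1+L_2=\Delta$. Also $U_kL_k\psi=0$, because $w_k(x_i)$ vanishes on the faces orthogonal to the $i$th axis of the cubes of the $k$th partition. Integrating each mixed term by parts twice, we get
\begin{align*}
\|L_k\psi\|^2&=\sum_i\big\|\partial_i\big(w_k(x_i)\partial_i\psi\big)\big\|^2+\sum_{i\ne l}\int w_k(x_i)w_k(x_l)\,(\partial_i\partial_l\psi)^2\\
&\le2\sum_{i,l}\|\partial_i\partial_l\psi\|^2+\frac8{d^2\ell^2}\|\nabla\psi\|^2
\le\frac8{d^2}\big(\|\Delta\psi\|^2+\ell^{-2}\|\nabla\psi\|^2\big).
\end{align*}

By density we may assume that $g$ is a trigonometric polynomial. Put $\psi=(1-\ell^2\Delta)^{-1}g$ and
$$
R=-\ell^2(\Delta\psi,g)=\ell^4\|\Delta\psi\|^2+\ell^2\|\nabla\psi\|^2.
$$
Then
$$
R=-\ell^2\sum_{k=1,2}(L_k\psi,\,g-U_kg)\le\big(16d^{-2}R\big)^{1/2}\cV_t(g)^{1/2},
$$
so $R\le16d^{-2}\cV_t(g)$. On an eigenfunction of $-\ell^2\Delta$ with eigenvalue $y$, the forms $\cH_t$ and $R$ have multipliers $1-e^{-ty/\ell^2}$ and $y/(1+y)$. Since $1-e^{-ty/\ell^2}\le\min\{1,4y\}\le5y/(1+y)$, we have $\cH_t(g)\le5R$.
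\end{proof}

From now on, $A$ and $\gamma$ satisfy~\eqref{hyp} with some $s>0$, to be chosen at the end. Set
$$
F=\chi_A,\qquad u_t=P_tF,\qquad v_t=P_t\gamma,\qquad V_t=u_t(1-u_t).
$$
Note that $V_t(x)$ is the variance of $F(x+Z_t)$. The hypothesis gives no useful pointwise bound on $V_t$, but it does give a bound in the sense of quadratic forms.

\begin{lemma}\label{form}
Let $L=156\Lambda$. For every $t>0$ and every Lipschitz $g$,
$$
\int g^2V_t\le L\Big(s\|g\|^2+\int g^2v_t+t\|\nabla g\|^2\Big).
$$
\end{lemma}
\begin{proof}
Write $y=x+Z_t$. We have $V_t(x)\le\mathbb E|F(x)-F(y)|^2$ and
$$
g(x)\big(F(x)-F(y)\big)=(gF)(x)-(gF)(y)+F(y)\big(g(y)-g(x)\big).
$$
By~\eqref{H} and Lemma~\ref{split},
\begin{equation}\label{f1}
\int g^2V_t\le4\cH_t(gF)+4\cH_t(g)\le4\Lambda\cV_t(gF)+4t\|\nabla g\|^2.
\end{equation}

Let $U$ be $U_1$ or $U_2$. Condition~\eqref{hyp} says that $U[(F-UF)^2]\le s+U\gamma$. The function $Ug\cdot UF$ is constant on the cubes, so
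\begin{align*}
\|gF-U(gF)\|^2&\le\|gF-Ug\cdot UF\|^2\le2\int(Ug)^2(F-UF)^2+2\|g-Ug\|^2\\
&\le2s\|g\|^2+2\int(Ug)^2\gamma+2\|g-Ug\|^2\\
&\le2s\|g\|^2+4\int g^2\gamma+6\|g-Ug\|^2.
\end{align*}
The last step used $\gamma\le1$. For the same reason, the inequality $g(x)^2\le2g(y)^2+2(g(x)-g(y))^2$ gives
$$
\int g^2\gamma\le2\int\gamma\,P_t(g^2)+4\cH_t(g)\le2\int g^2v_t+4t\|\nabla g\|^2.
$$
Adding the estimates for $U_1$ and $U_2$, we find
$$
\cV_t(gF)\le4s\|g\|^2+16\int g^2v_t+38t\|\nabla g\|^2.
$$
Substituting this in~\eqref{f1} proves the lemma.
\end{proof}

Because $F$ takes only two values, the coefficient of the gradient can be made as small as we wish.

\begin{lemma}\label{improve}
For every integer $N\ge2$, every $t>0$, and every Lipschitz $g$,
$$
\int g^2V_t\le LN\Big(s\|g\|^2+\int g^2v_t\Big)+\frac{2L}{N}\,t\|\nabla g\|^2.
$$
\end{lemma}
\begin{proof}
Let $\omega=\pi/(2N)$ and $\tau=t(1-\cos\omega)$. Then $\tau<t$ and $\tau\le2t/N^2$. Take independent copies $Z,Z'$ of $Z_t$ and, as in~\cite{ko}, put
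$$
Y_k=Z\cos k\omega+Z'\sin k\omega,\qquad k=0,\dots,N.
$$
The vectors $Y_0$ and $Y_N$ are independent, so $F(x+Y_0)\ne F(x+Y_N)$ with probability $2V_t(x)$. The pair $(Y_k,Y_{k+1})$ has the law of $(W+W_1,W+W_2)$, where $W,W_1,W_2$ are independent and distributed as $Z_{t-\tau},Z_\tau,Z_\tau$. Hence $F(x+Y_k)\ne F(x+Y_{k+1})$ with probability $2P_{t-\tau}V_\tau(x)$. The union bound gives
$$
V_t\le N\,P_{t-\tau}V_\tau.
$$

We may assume that $g\not\equiv0$. Then $\tilde g=(P_{t-\tau}(g^2))^{1/2}$ is smooth and positive, and
$$
\|\tilde g\|=\|g\|,\qquad\int\tilde g^2v_\tau=\int g^2v_t,\qquad
|\nabla\tilde g|^2=\frac{|P_{t-\tau}(g\nabla g)|^2}{P_{t-\tau}(g^2)}\le P_{t-\tau}\big(|\nabla g|^2\big).
$$
Since $\int g^2V_t\le N\int\tilde g^2V_\tau$, it remains to apply Lemma~\ref{form} to $\tilde g$ at time $\tau$.
\end{proof}

The Bellman functions enter in the next lemma. Let
$$
\beta(y)=\big(y(1-y)-\tfrac1{16}\big)_+^2,\qquad\kappa=\int_0^1y(1-y)\beta(y)\,dy\in(0,1).
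$$

\begin{lemma}\label{bell}
We have
$$
\int_0^\infty\!\!\int\beta(u_t)|\nabla u_t|^2\,dx\,dt\ge\kappa|A|(1-|A|),\qquad
\int_0^\infty\!\!\int v_t^2|\nabla u_t|^2\,dx\,dt\le8\|\gamma\|^2.
$$
\end{lemma}
\begin{proof}
If $\Phi$ is a $C^2$ function on $[0,1]^2$, the heat equation gives
$$
-\frac{d}{dt}\int\Phi(u_t,v_t)=\sum_i\int d^2\Phi(u_t,v_t)\big[\partial_iu_t,\partial_iv_t\big],
$$
where $d^2\Phi[\cdot,\cdot]$ is the Hessian quadratic form. First take $\Phi(u,v)=\Psi(u)$ with $\Psi''=\beta$. With $q=|A|$, the first integral in the lemma equals
$$
q\Psi(1)+(1-q)\Psi(0)-\Psi(q)=\int_0^1\min\{q,y\}\big(1-\max\{q,y\}\big)\beta(y)\,dy\ge\kappa q(1-q).
$$
Next take $\Phi(u,v)=v^2(u^2+7)$. Then
$$
d^2\Phi(u,v)[\xi,\eta]=v^2\xi^2+(v\xi+4u\eta)^2+14(1-u^2)\eta^2\ge v^2\xi^2.
$$
As $\Phi\ge0$, the second integral is at most $\int\Phi(F,\gamma)\le8\|\gamma\|^2$.
\end{proof}

We can now choose the constants. Let
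$$
N=\lceil32L/\kappa\rceil,\qquad b=LN,\qquad s=\frac1{32b},
$$
and apply Lemma~\ref{improve} to
$$
g_t=\big(V_t-\tfrac1{16}-bv_t\big)_+.
$$
Where $g_t>0$ we have $V_t-bs-bv_t>\frac1{32}$. Also $|\nabla g_t|\le|\nabla u_t|+b|\nabla v_t|$. Therefore
$$
\|g_t\|^2\le\frac{64L}{N}\,t\|\nabla g_t\|^2\le2\kappa t\big(2\|\nabla u_t\|^2+2b^2\|\nabla v_t\|^2\big).
$$
For any $f\in L^2$, the integral $2\int_0^\infty\|\nabla P_tf\|^2dt$ equals the variance of $f$. Hence
\begin{equation}\label{upper}
\int_0^\infty\|g_t\|^2\,\frac{dt}{t}\le2\kappa\big(|A|(1-|A|)+b^2\|\gamma\|^2\big).
\end{equation}

On the other hand, $\beta(u_t)\le2g_t^2+2b^2v_t^2$. The formula
$$
\nabla u_t(x)=\frac1{2t}\,\mathbb E\big[(F(x+Z_t)-u_t(x))Z_t\big]
$$
and the Cauchy--Schwarz inequality in the direction of $\nabla u_t(x)$ give $|\nabla u_t|^2\le V_t/(2t)\le1/(8t)$. Lemma~\ref{bell} and~\eqref{upper} now yield
$$
\kappa|A|(1-|A|)\le\frac14\int_0^\infty\|g_t\|^2\,\frac{dt}t+16b^2\|\gamma\|^2\le\frac\kappa2|A|(1-|A|)+17b^2\|\gamma\|^2.
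$$
Since $\|\gamma\|^2\le\int\gamma$, Lemma~\ref{key} holds with $C_0=34b^2/\kappa$. \qed

\section{Proof of Theorem~\ref{t2}}\label{s4}

Let $s$, $C_1$, and $\rho$ correspond to $S=\{0,\frac13\}$. We begin by moving Lemma~\ref{three} to $\R^n$.

\begin{lemma}\label{euclid}
Let $\R^n$ be the disjoint union of $A$, $B$, and $G$, where $A$ and $G$ have finite measure. If $\min\{\theta_A(J),\theta_B(J)\}\le s$ for every cube $J$ of the two lattices, then $|A|\le C_1|G|$.
\end{lemma}
\begin{proof}
We may assume that $A$ is bounded: move the part of $A$ outside a large ball into $G$, and then let the radius grow. Take a large even $r$, and identify $Q=[-2^{r-1},2^{r-1})^n$ with the torus $\R^n/2^r\Z^n$. Since $2^{r+j}\equiv(-1)^j\pmod3$ for $j\ge-r$, our cubes of side at most $2^r$ project onto the cubes of $D^0$ and $D^{1/3}$, dilated by $2^r$.

A cube of this torus in which $A$ has density greater than $s$ meets $A$ and has volume less than $|A|/s$. For large $r$ it is therefore a cube of $\R^n$ lying inside $Q$. So Lemma~\ref{three} applies to $A$, $B\cap Q$, and $G\cap Q$. Finally, $|B\cap Q|>|A|$ for large $r$.
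\end{proof}

With this lemma in place of Lemma~\ref{three}, the proof of Lemma~\ref{good} works on $\R^n$ for $m=0$ and $\lambda>0$; if $|\Omega_a|=\infty$ there is nothing to prove. Put $f=\varphi-m$, and observe that
$$
\{M^\#_s\varphi>a\}\subset\Omega_a\subset\{M_s^\#\varphi\ge a\}.
$$
In both settings, taking $a=\eps\lambda$ gives
$$
|\{|f|>(1+2\eps)\lambda\}|\le\rho\,|\{|f|>\lambda\}|+2\,|\{M_s^\#\varphi\ge\eps\lambda\}|.
$$
Integrate against $p\lambda^{p-1}d\lambda$ with $\eps=(1-\rho)/(4p)$. Since $(1+2\eps)^{-p}\ge1-2\eps p$, we obtain
$$
\tfrac12(1-\rho)\|f\|_p^p\le2\eps^{-p}\|M_s^\#\varphi\|_p^p,
$$
provided that $\|f\|_p<\infty$. This is the required bound, with $C=16(1-\rho)^{-2}$.

In general, apply the bound to $f_k=\operatorname{sign}(f)\min\{(|f|-\frac1k)_+,k\}$. This function is in $L^p$, and on the torus it has median $0$. It is a $1$-Lipschitz function of $f$, so $M_s^\#f_k\le M_s^\#\varphi$. Let $k\to\infty$. \qed

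\section{Proof of Theorem~\ref{t3}}\label{s5}

First we prove~\eqref{ros} for finite $n$, by the stopping argument of~\cite{burk}. Fix $J\in D_j^0$ and $a>0$, and put $b=a\sqrt{s/2}$. Let
$$
\varphi_l=E_{l+1}\varphi-E_l\varphi,\qquad\sigma_l^2=\sum_{i=j}^lE_i\varphi_i^2,\qquad
\psi=\sum_{l\ge j}\varphi_l\,\chi_{\{\sigma_l\le b\}}.
$$
Since $\sigma_l$ is constant on the cubes of $D_l^0$, we have $\av{\psi^2}{J}\le b^2$. Moreover, $\psi=\varphi-\av{\varphi}{J}$ almost everywhere on $J\cap\{\sigma(\varphi)\le b\}$. By Chebyshev's inequality, $J$ is $a$-good unless the set $\{\sigma(\varphi)>b\}$ has density greater than $s/2$ in $J$.

The same is true for the second lattice. Passing to maximal cubes in each lattice, we get
$$
|\{M_s^\#\varphi>a\}|\le|\Omega_a|\le\frac2s\Big(|\{\sigma(\varphi)>b\}|+|\{\sigma'(\varphi)>b\}|\Big).
$$
Thus $\|M_s^\#\varphi\|_p\le(2/s)^{3/2}\big(\|\sigma(\varphi)\|_p+\|\sigma'(\varphi)\|_p\big)$. Now~\eqref{ros} follows from Theorem~\ref{t2}, because $\|\varphi-\int\varphi\|_p\le2\|\varphi-m\|_p$.

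On $\T^\infty$, let $\Pi_n$ denote integration in the variables $x_i$ with $i>n$. It commutes with $E_j$ and $E_j'$. By Jensen's inequality, $\sigma(\Pi_n\varphi)^2\le\Pi_n(\sigma(\varphi)^2)$, so $\|\sigma(\Pi_n\varphi)\|_p\le\|\sigma(\varphi)\|_p$ for $p\ge2$. The same holds for $\sigma'$. Apply~\eqref{ros} to $\Pi_n\varphi$ and let $n\to\infty$.

It remains to extend Theorem~\ref{t1}. Its proof used only~\eqref{gl} with $|\Omega_a|=0$, so we verify that inequality. Let $E$ be any of the operators $E_j,E_j'$. Chebyshev's inequality gives $E\chi_{\{|\varphi-E\varphi|>a\}}\le s$. Put
$$
A=\{\varphi>m+\lambda+2a\},\qquad B=\{\varphi\le m+\lambda\},\qquad G=\T^\infty\setminus(A\cup B).
$$
Then $E\chi_A\le s$ where $E\varphi\le m+\lambda+a$, and $E\chi_B\le s$ elsewhere.

Choose sets $A_n$ that depend on the first $n$ variables and satisfy $|A\triangle A_n|\to0$. Let $G_n=G\cup(A\triangle A_n)$. The set $A_n$ lies in $A\cup G_n$, and its complement lies in $B\cup G_n$. Hence
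$$
E\chi_{A_n}\,(1-E\chi_{A_n})\le s+E\chi_{G_n}.
$$
Applying $\Pi_n$, we see that~\eqref{hyp} holds on $\T^n$ for $A_n$ and $\gamma=\Pi_n\chi_{G_n}$. By Lemma~\ref{key}, $|A_n|(1-|A_n|)\le C_0|G_n|$. In the limit $|A|(1-|A|)\le C_0|G|$. As $|A|\le\frac12$, this gives $|A|\le C_1|G|$, which is the required form of~\eqref{gl}. The lower tail is symmetric. \qed

\section{Is the condition $d(S)>0$ necessary?}\label{s6}

Theorem~\ref{t4} says that it is. The upper bound in that theorem follows from~\eqref{one}, since $\|\varphi\|_{\{0\}}\le\|\varphi\|_S$. The remaining assertions come from the following example.

\begin{lemma}\label{example}
If $d(S)=0$, then for every $n$ there is a function $\varphi\ge0$ on $\T^n$ such that
$$
\|\varphi\|_S^2\le\frac{\pi^2}6,\qquad|\{\varphi>0\}|\le2^{-n},\qquad|\{\varphi=2^{n/2}\}|\ge2^{-n-1}.
$$
\end{lemma}
\begin{proof}
Let $\eps\in(0,\frac14)$, and choose $j\ge1$ such that $\dist(2^j\alpha,\Z)\le\eps$ for all $\alpha\in S$. Dilate the torus by $2^j$. Each cube of $D_j^\alpha$ then has the form $k+\eta\one+[0,1)^n$, with $k\in\Z^n$ and $|\eta|\le\eps$. On $R=[-\eps,1+\eps]^n$ define
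$$
Y(x)=\min_i\min\{x_i+\eps,\,1+\eps-x_i\},\qquad\varphi=\min\Big\{2^{n/2},\,\log^+\frac{Y}{2\eps}\Big\}.
$$
Extend $\varphi$ with period $2$ in each variable, setting it equal to zero outside $R+2\Z^n$. It vanishes outside $(\eps,1-\eps)^n+2\Z^n$. The two claims about level sets hold once $\eps$ is small.

On a cube of side at least $2$, the function $\varphi$ has the same distribution as on the whole torus. There $\av{\varphi^2}{J}\le1$.

A cube $J\in D^S$ of side at most $1$ lies in some $k+\eta\one+[0,1)^n$. If $k\notin2\Z^n$, then $\varphi=0$ on $J$. Otherwise we may assume that $J\subset R$. Let $H(y)=-\log\theta_{\{Y>y\}}(J)$. The density here is a product of $n$ functions of $y$, each concave where it is positive. Thus $H$ is convex where it is finite, and $H(0)=0$. So $H(y)/y$ is non-decreasing, and for almost all $x,x'\in J$
$$
|\varphi(x)-\varphi(x')|\le|\log Y(x)-\log Y(x')|\le|\log H(Y(x))-\log H(Y(x'))|.
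$$
The law of $Y$ on $J$ has no atoms, so $H(Y)$ has the standard exponential distribution. Its logarithm has variance $\pi^2/6$, which therefore bounds the variance of $\varphi$ on $J$.
\end{proof}

For this function, $\varphi^*$ equals $2^{n/2}$ on at least a quarter of the interval $(0,2^{1-n})$ and vanishes on at least half of it. Hence $\|\varphi^*\|_{\BMO}^2\ge2^n/8$. Since $8\pi^2/6<16$, the lower bound in Theorem~\ref{t4} follows. Finally, $0$ is a median of $\varphi$, and the value $2^{n/2}$ is taken on a set of measure at least $2^{-n-1}$. This rules out~\eqref{tail} for $h(t)=t^2$ with a constant independent of $n$. \qed

\end{document}
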